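\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Xin}{X_{\mathrm{in}}}
\newcommand{\Th}{\mathsf{T}_h}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assume}[thm]{Assumption}
\numberwithin{equation}{section}
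\allowdisplaybreaks

\title[Inviscid stochastic variational wave equation]
{The inviscid variational wave equation with non-degenerate transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the variational wave equation on the circle with Stratonovich transport noise. Pang proved that this problem is well posed when viscosity is added. We show that no viscosity is needed if the noise coefficient has no zero. For a wave speed with locally Lipschitz derivative and any finite-energy datum, the inviscid equation then has a unique global pathwise solution. This solution satisfies the energy equality and is the strong limit of the viscous solutions. Almost surely, smooth waves never break. For $C^1$ wave speeds we obtain martingale solutions. The proofs rest on a Lipschitz estimate in the energy space that is uniform in the viscosity. For a non-constant wave speed, such an estimate holds if and only if the noise coefficient has no zero.
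\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Background}
This paper concerns a stochastic perturbation of the variational wave equation
\begin{equation}\label{eq:det}
\pd_{tt}^2u=c(u)\,\pd_x\big(c(u)\,\pd_xu\big)
\end{equation}
on $[0,T]\times\T$, where $\T=\R/\mathbb{Z}$ and $T<\infty$ is arbitrary.

Equation \eqref{eq:det} models orientation waves in nematic liquid crystals \cite{HS}. Unless $c$ is constant, smooth solutions can break: $u$ stays bounded while its gradient blows up \cite{GHZ}. They can be continued as dissipative solutions \cite{ZZ} or as conservative solutions \cite{BZ,BCZ}, so weak solutions are not unique. The picture is similar with additive noise. For that case, Guelmame and Vovelle \cite{GV} proved blow-up and, for monotone $c$, the existence of dissipative martingale solutions.

Transport noise was introduced into \eqref{eq:det} by Pang \cite{Pang}. With $\tilde c=c'/(4c)$, a viscosity $\nu$ and a real Brownian motion $W$, his system for the Riemann invariants is
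\begin{equation}\label{eq:RS}
\begin{aligned}
\d R&=\big[\nu\pd_{xx}^2R+\pd_x(c(u)R)-\tilde c(u)(R-S)^2\big]\d t+\sigma\,\pd_x(R+S)\circ\d W,\\
\d S&=\big[\nu\pd_{xx}^2S-\pd_x(c(u)S)-\tilde c(u)(R-S)^2\big]\d t+\sigma\,\pd_x(R+S)\circ\d W,\\
R-S&=2c(u)\,\pd_xu.
\end{aligned}
\end{equation}
His hypotheses, which are in force throughout, are the following.

\begin{assume}\label{as:main}
The speed $c\in C^1(\R)$ satisfies $\kappa^{-1}\le c\le\kappa$ and $\abs{c'}\le\kappa$ for some $\kappa>1$, and $\sigma\in W^{2,\infty}(\T)$.
\end{assume}

Set $F(u)=\int_0^uc$, $a=c\circ F^{-1}$ and $b=2\sigma$. We use the unknown $X=(w,v)$, where $w=F(u)$ and $v=(R+S)/2$. Then $R=v+\pd_xw$ and $S=v-\pd_xw$. Adding and subtracting the equations in \eqref{eq:RS} gives the It\^o system
\begin{equation}\label{eq:main}
\begin{aligned}
\pd_tw&=\nu\pd_{xx}^2w+a(w)v-\theta\int_\T a(w)v\,\d x,\\
\d v&=\Big[\nu\pd_{xx}^2v+\pd_x\big(a(w)\pd_xw\big)-a'(w)(\pd_xw)^2+\tfrac12b\,\pd_x(b\,\pd_xv)\Big]\d t+b\,\pd_xv\,\d W.
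\end{aligned}
\end{equation}
The parameter $\theta\in\{0,1\}$ fixes the constant of integration left free by \eqref{eq:RS}. The normalisation in \cite{Pang} is $\int_\T w\,\d x=0$, which corresponds to $\theta=1$. For $\theta=\nu=0$ we have $v=\pd_tu$, and \eqref{eq:main} is the wave equation
\[
\d\,\pd_tu=c(u)\,\pd_x\big(c(u)\,\pd_xu\big)\,\d t+2\sigma\,\pd_x\pd_tu\circ\d W.
\]
All our results hold for both values of $\theta$.

Let $\cH^s=H^{1+s}(\T)\times H^s(\T)$ and $\cH=\cH^0$. Thus $X\in\cH^s$ means that $R,S\in H^s$. We put
\[
\cE(X)=\int_\T(\pd_xw)^2+v^2\,\d x=\frac12\int_\T R^2+S^2\,\d x,\qquad
\norm{X}_\cH^2=\Big(\int_\T w\,\d x\Big)^2+\cE(X).
\]
The energy equality for a solution with datum $\Xin$ reads
\begin{equation}\label{eq:energy}
\begin{aligned}
\cE(X(t))&+2\nu\int_0^t\cE(\pd_xX)\,\d t'\\
&=\cE(\Xin)+\int_0^t\!\!\int_\T(\sigma^2)''v^2\,\d x\,\d t'-2\int_0^t\!\!\int_\T\sigma'v^2\,\d x\,\d W.
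\end{aligned}
\end{equation}

The main theorem of \cite{Pang} states that, for $\nu>0$ and $L^2$ data with $2p_0>4$ moments, \eqref{eq:RS} has a unique pathwise solution, continuous in $L^2$. The uniqueness proof there depends on $\nu>0$. The inviscid problem is left for later work, with dissipative martingale solutions as the goal. We know of no earlier existence theorem for it. Our main result extends Pang's theorem to $\nu=0$ for non-degenerate noise.

\begin{thm}\label{thm:main}
Suppose that $\sigma$ has no zero and that $c'$ is locally Lipschitz. Let $\Xin$ be any $\mathcal F_0$-measurable $\cH$-valued random variable.
\begin{itemize}
\item[(i)] For every $\nu\in[0,1]$, including $\nu=0$, the system \eqref{eq:main} has a unique pathwise solution $X^\nu$ in the sense of Definition \ref{def:sol}. Its paths lie in $C([0,T];\cH)$, and it satisfies \eqref{eq:energy}.

\item[(ii)] If $\Xin\in\cH^s$ a.s.\ for some $s\in[0,1]$, then the variables $\sup_{t\le T}\norm{X^\nu(t)}_{\cH^s}$, $\nu\in[0,1]$, are a.s.\ finite and bounded in probability. If $s>1/2$, then $R$, $S$ and $\pd_xu$ are a.s.\ bounded on $[0,T]\times\T$, so there is no wave-breaking.

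\item[(iii)] As $\nu\downarrow0$, $X^\nu\to X^0$ in $C([0,T];\cH)$ in probability. The convergence holds in $L^p(\Omega)$, $0<p<\infty$, if $\Ex\norm{\Xin}_\cH^p<\infty$. In the setting of {\rm(ii)}, the variables $\nu^{-s/2}\sup_{t\le T}\norm{X^\nu-X^0}_\cH$ are bounded in probability.

\item[(iv)] For all $M,\ep>0$ there is a constant $C$ such that, for every $\nu\in[0,1]$, any two solutions with viscosity $\nu$ and deterministic data of norm at most $M$ satisfy
\begin{equation}\label{eq:lip}
\Pb\Big(\sup_{t\le T}\norm{X_1(t)-X_2(t)}_\cH>C\norm{X_1(0)-X_2(0)}_\cH\Big)\le\ep.
\end{equation}
\end{itemize}
\end{thm}

We assume no sign for $c'$ and no moment for $\Xin$. Uniqueness holds among all finite-energy weak solutions, with no admissibility condition. The noise may be arbitrarily weak: any constant $\sigma\ne0$ is allowed, and the energy of $X^0$ is then conserved along almost every path.

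Existence does not need the extra regularity of $c$.

\begin{thm}\label{thm:mart}
Suppose only that Assumption \ref{as:main} holds and that $\sigma$ has no zero. For every initial law on $\cH$, the system \eqref{eq:main} with $\nu=0$ has a martingale solution with paths in $C([0,T];\cH)$ that satisfies \eqref{eq:energy}. Moreover, solutions $X^\nu$ with $\nu\downarrow0$ and a common datum, such as those of \cite{Pang}, have tight laws on $C([0,T];\cH)$. Every limit point is the law of such a martingale solution.
\end{thm}

One would like Theorem \ref{thm:main} to hold for every $\sigma$. It does not: a single zero destroys even uniform continuity.

\begin{thm}\label{thm:sharp}
Suppose that $c$ is not constant and that $\sigma$ vanishes at some point. There are sequences $\nu_n\to0$ and $t_n\to0$ of positive numbers, and two sequences of smooth deterministic data, bounded in $\cH$ and with $\int_\T w\,\d x=0$, with the following property. The corresponding solutions $X_{1,n},X_{2,n}$ with viscosity $\nu_n$ satisfy
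\[
\norm{X_{1,n}(0)-X_{2,n}(0)}_\cH\to0,\qquad
\Pb\big(\norm{X_{1,n}(t_n)-X_{2,n}(t_n)}_\cH\ge1\big)\to1.
\]
\end{thm}

Consequently, if $c$ is non-constant and $c'$ is locally Lipschitz, then \eqref{eq:lip} holds uniformly in $\nu\in(0,1]$ \emph{if and only if} $\sigma$ has no zero. We do not settle whether inviscid weak solutions exist when $\sigma$ has zeros, or whether they are unique when $c$ is merely $C^1$.

\subsection{The role of the noise}
A noise with constant coefficient that transports every unknown can be removed by a random translation, so it cannot prevent singularities. This is the situation for the Hunter--Saxton and Camassa--Holm equations of \cite{HKP,GHKP} when $\sigma$ is constant. In \eqref{eq:main} the noise transports $v$ but not $w$. Singularities of $v$ move along Brownian paths, while those of $\pd_xw$ stay in place, so the two interact only weakly.

Liu and Luo \cite{LL} studied semilinear wave equations with transport noise on the velocity. They obtained martingale solutions, and a scaling limit in which the It\^o correction becomes a strong damping. For viscous fluids, suitably large small-scale transport noise is known to delay or prevent blow-up with high probability \cite{FL,Ag}. Here no scaling limit is taken, and the conclusions hold with probability one. The noise also dissipates no energy when $\sigma$ is constant.

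\subsection{Strategy and outline of paper}
Section \ref{sec:visc} collects what we need for $\nu>0$. Section \ref{sec:stab} contains the main estimate, Proposition \ref{prop:key}, which compares two solutions uniformly in $\nu\ge0$.

To explain that estimate, take $b=1$ and $\nu=\theta=0$, and let $K=(1-\frac12\pd_{xx}^2)^{-1}$. The terms that lose a derivative are removed by passing to
\[
u+Kv\qquad\text{and}\qquad v+K\pd_x\big(c(u)^2\pd_xu\big).
\]
Inverting the generator of the noise in this way is a form of the It\^o--Tanaka trick of Flandoli, Gubinelli and Priola \cite{FGP}. The first variable is an analogue of the one used by Pego \cite{Pego} in viscoelasticity.

There remains the source $cc'(\pd_xu)^2$, which is only in $L^1_x$. To handle it, we measure the velocity in $L^2(\Phi\,\d x)$, with a random weight $\Phi=K\rho$ where $\rho\gtrsim1+(\pd_xu)^2$. The It\^o correction then produces a negative term with density $\rho$, and this term absorbs the source. The device is akin to the weights used for local smoothing in dispersive equations \cite{Doi}.

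In Section \ref{sec:limit} we apply the estimate to translates of one solution, which gives regularity and compactness. We then apply it to solutions with different viscosities, following Bona and Smith \cite{BS}. This proves Theorems \ref{thm:main} and \ref{thm:mart}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp} by changing the speed of a high-frequency wave through its background, in the spirit of Koch and Tzvetkov \cite{KT}.

\subsection{Definitions of solutions}
A stochastic basis consists of a filtered probability space $(\Omega,\mathcal F,\{\mathcal F_t\},\Pb)$ satisfying the usual conditions, and an $\{\mathcal F_t\}$-Brownian motion $W$.

\begin{defin}[Pathwise solutions]\label{def:sol}
Given a stochastic basis, a solution of \eqref{eq:main} with datum $\Xin$ is an adapted $\cH$-valued process $X$ such that, almost surely:
\begin{itemize}
\item[(i)] $X$ is weakly continuous in $\cH$ and $X(0)=\Xin$;
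\item[(ii)] $X\in L^2(0,T;\cH^1)$ if $\nu>0$;
\item[(iii)] the time-integrated form of \eqref{eq:main} holds in $\cH^{-2}$ for all $t\in[0,T]$.
\end{itemize}
\end{defin}

\begin{defin}[Martingale solutions]
A martingale solution with initial law $\Lambda$ is a stochastic basis together with a solution on it whose datum has law $\Lambda$.
\end{defin}

The solutions of \cite{Pang} satisfy Definition \ref{def:sol} with $\theta=1$. If $X$ is a solution and $\Omega_0\in\mathcal F_0$, then $\mathbf 1_{\Omega_0}X$ is also a solution. Hence it suffices to prove almost sure statements, and statements in probability, for data bounded by a deterministic constant. We use this reduction freely.

\section{The viscous system}\label{sec:visc}

In this section $\sigma$ may have zeros. We use two classical results for a Gelfand triple $\mathcal V\subset\mathcal K\subset\mathcal V^*$ of Hilbert spaces \cite[Theorems 4.2.4 and 4.2.5]{PR}.

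First, let $\mathcal A:\mathcal V\to\mathcal V^*$ and $\mathcal B:\mathcal V\to\mathcal K$ be Lipschitz and vanish at $0$. Suppose that, for some $\alpha>0$,
\begin{equation}\label{eq:mono}
2\langle\mathcal AX-\mathcal AX',X-X'\rangle+\norm{\mathcal BX-\mathcal BX'}_{\mathcal K}^2\le-\alpha\norm{X-X'}_{\mathcal V}^2+C\norm{X-X'}_{\mathcal K}^2.
\end{equation}
Then $\d X=\mathcal AX\,\d t+\mathcal BX\,\d W$ has a unique solution in $L^2(\Omega\times[0,T];\mathcal V)$ for each datum in $L^2(\Omega;\mathcal K)$.

Second, an It\^o process in $L^2_t\mathcal V$, with datum in $\mathcal K$, drift in $L^2_t\mathcal V^*$ and diffusion coefficient in $L^2_t\mathcal K$, is continuous in $\mathcal K$. Its squared $\mathcal K$-norm obeys It\^o's formula.

\begin{lem}\label{lem:energy}
Every solution with $\nu\in(0,1]$ is continuous in $\cH$ and satisfies \eqref{eq:energy}. Every continuous solution with $\nu\in[0,1]$ that satisfies \eqref{eq:energy} obeys
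\begin{equation}\label{eq:moments}
\Ex\Big[\Big(\sup_{t\le T}\norm{X}_\cH^2+\nu\int_0^T\norm{X}_{\cH^1}^2\,\d t\Big)^{p/2}\,\Big|\,\mathcal F_0\Big]\le C\norm{\Xin}_\cH^p
\end{equation}
for all $p>0$, where $C$ depends only on $p,T,\kappa,\sigma$.
\end{lem}

\begin{proof}
For $\nu>0$, apply It\^o's formula in the triple $\cH^1\subset\cH\subset\cH^{-1}$. Since $\pd_x(a\,\pd_xw)-a'(\pd_xw)^2=a\,\pd_{xx}^2w$, the nonlinear terms cancel:
\[
\int_\T\pd_xw\,\pd_x(av)+v\,a\,\pd_{xx}^2w\,\d x=0.
\]
The noise terms give
\begin{equation}\label{eq:noise}
\begin{aligned}
\langle b\,\pd_x(b\,\pd_xv),v\rangle+\norm{b\,\pd_xv}_{L^2}^2&=\int_\T(\sigma^2)''v^2\,\d x,\\
2\langle b\,\pd_xv,v\rangle&=-2\int_\T\sigma'v^2\,\d x.
\end{aligned}
\end{equation}
This proves \eqref{eq:energy}.

Next, $\frac{\d}{\d t}\int_\T w\,\d x=(1-\theta)\int_\T av\,\d x$. Hence $\Theta=\norm{X}_\cH^2+2\nu\int_0^t\cE(\pd_xX)\,\d t'$ satisfies $\d\Theta=\Theta(\alpha_1\,\d t+\alpha_2\,\d W)$, where $\abs{\alpha_1}+\abs{\alpha_2}\le C(\kappa,\sigma)$. So $\Theta(t)$ equals $\Theta(0)$ times a stochastic exponential with bounded coefficients, and \eqref{eq:moments} follows.
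\end{proof}

The following lemma is contained in \cite{Pang} when $\theta=1$. We include a short proof that also covers $\theta=0$.

\begin{lem}\label{lem:visc}
If $c'$ is locally Lipschitz and $\nu\in(0,1]$, then \eqref{eq:main} has a unique solution for each $\mathcal F_0$-measurable datum in $\cH$.
\end{lem}

\begin{proof}
Since $H^1\subset L^\infty$ and $L^1\subset H^{-1}$, the nonlinear part of the drift is Lipschitz from bounded subsets of $\cH$ into $\cH^{-1}$. Compose it with the radial retraction of $\cH$ onto the ball of radius $n$. By \eqref{eq:noise} and Young's inequality, the truncated system satisfies \eqref{eq:mono}. For a bounded datum its solution solves \eqref{eq:main} until it leaves the ball. The proof of \eqref{eq:moments} applies up to this exit time, so the probability of leaving before time $T$ is $O(n^{-2})$. Letting $n\to\infty$ gives existence. Uniqueness follows from \eqref{eq:mono} and Gronwall's inequality up to the exit times.
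\end{proof}

\section{Stability estimates uniform in the viscosity}\label{sec:stab}

In Sections \ref{sec:stab} and \ref{sec:limit}, $\sigma$ has no zero. Replacing $(\sigma,W)$ by $(-\sigma,-W)$ if necessary, we assume that $\sigma>0$.

\subsection{Straightening the noise}
Let $y=\int_0^x\d x'/b(x')$, which ranges over a circle $\T_\ell=\R/\ell\mathbb Z$. Regard $\beta=1/b$ as a function of $y$. Then $\beta\in W^{2,\infty}(\T_\ell)$ and $\beta_*:=\min\beta>0$. Writing $\pd=\pd_y$, we have
\[
b\,\pd_x=\pd,\qquad\pd_{xx}^2=\Delta_\beta:=\beta\pd(\beta\pd\,\cdot)=\pd(\beta^2\pd\,\cdot)-\beta\beta'\pd.
\]
The change of variable preserves $H^s$ for $\abs{s}\le2$, with equivalent norms. In these two sections, all spatial norms and integrals are taken over $\T_\ell$, and $\norm{\cdot}$ is the $L^2$ norm. We write $\Th f=f(\cdot+h)$, and $J_\ep$ denotes convolution with a standard non-negative mollifier.

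Let $u=F^{-1}(w)$ and $\bu=(u,v)$. We have $\pd w=c(u)\pd u$ and $\pd^2w=c(u)\pd^2u+c'(u)(\pd u)^2$. Therefore, on bounded subsets of $\cH$,
\begin{equation}\label{eq:equiv}
\norm{X_1-X_2}_\cH\simeq\norm{\bu_1-\bu_2}_\cH,\qquad\norm{X}_{\cH^1}\simeq\norm{\bu}_{\cH^1}.
\end{equation}
Every solution has $w\in H^1(0,T;L^2)$ a.s., so the chain rule applies and \eqref{eq:main} becomes
\begin{equation}\label{eq:uv}
\begin{aligned}
\pd_tu&=\nu\Delta_\beta u+v+\mathsf A+\nu\mathsf D,\\
\d v&=\big(\nu\Delta_\beta v+\tfrac12\pd^2v+\pd\mathsf P+\mathsf g\big)\d t+\pd v\,\d W.
\end{aligned}
\end{equation}
Here, with $G(u)=\int_0^uc^2$,
\begin{align*}
\mathsf A&=-\frac{\theta}{c(u)}\int\frac{c(u)v}{\beta}\,\d y,&
\mathsf D&=\beta^2\frac{c'(u)}{c(u)}(\pd u)^2,\\
\mathsf P&=\beta^2\pd G(u),&
\mathsf g&=-\beta^2(cc')(u)(\pd u)^2-\beta\beta'c(u)^2\pd u.
\end{align*}
The translate $\Th\bu$ solves \eqref{eq:uv} with $\beta$ replaced by $\Th\beta$.

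For a solution $X$ with $\norm{\Xin}_\cH^2\le N$, define the stopping time
\[
\tau_N(X)=T\wedge\inf\Big\{t:\norm{X(t)}_\cH^2+\nu\int_0^t\norm{X}_{\cH^1}^2\,\d t'>N\Big\}.
\]
The quantity in braces is lower semicontinuous in $t$, so it is at most $N$ on $[0,\tau_N]$. Weakly continuous paths are bounded, so a.s.\ $\tau_N=T$ for all large $N$. Whenever \eqref{eq:moments} holds,
\begin{equation}\label{eq:tau}
\Pb(\tau_N(X)<T)\le CN^{-1}\,\Ex\norm{\Xin}_\cH^2,
\end{equation}
uniformly in $\nu$.

\subsection{A corrector for the displacement}
Let $K=(1-\frac12\pd^2)^{-1}$. It maps $H^s$ to $H^{s+2}$ and satisfies
\begin{equation}\label{eq:K}
\tfrac12\pd^2K=K-\mathrm{Id}.
\end{equation}
Its convolution kernel $\mathsf k(y)=2^{-1/2}\sum_{n\in\mathbb Z}e^{-\sqrt2\abs{y+n\ell}}$ is positive and Lipschitz, and has integral one. In particular, $K$ is bounded from $L^1$ to $C^1$.

Both solutions of \eqref{eq:uv} and their differences solve linear systems of the form
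\begin{equation}\label{eq:lin}
\begin{aligned}
\pd_tU&=\nu\Delta_\beta U+V+A+\sqrt\nu\,D,\\
\d V&=\big(\nu\Delta_\beta V+\tfrac12\pd^2V+\pd P+g+\sqrt\nu\,B\big)\d t+\pd V\,\d W.
\end{aligned}
\end{equation}
Here $\beta$ may be replaced by any of its translates. When $\nu=0$, all terms carrying a factor $\nu$ or $\sqrt\nu$ are absent, here and below.

\begin{lem}\label{lem:Z}
Let $(U,V)$ solve \eqref{eq:lin} with $\nu\in[0,1]$, and have the regularity required in Definition \ref{def:sol}. Suppose that
\[
\mathsf n:=\norm{U}_{H^1}+\norm{V}+\norm{A}_{H^1}+\norm{D}+\norm{P}+\norm{g}_{L^1}+\norm{B}_{H^{-1}}
\]
is a.s.\ square integrable in time. Set $Z=U+KV$. For each Lipschitz function $\phi$ on $\T_\ell$,
\[
\d\int\phi\,(\pd Z)^2\,\d y=I[\phi]\,\d t+2\int\phi\,\pd Z\,K\pd^2V\,\d y\,\d W,
\]
where, with constants $\alpha,C>0$ depending only on $\sigma$,
\[
\abs{I[\phi]}\le C\norm{\phi}_{W^{1,\infty}}\big(\mathsf n^2+\nu\norm{U}_{H^2}^2\big),\qquad
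I[1]\le-\alpha\nu\norm{U}_{H^2}^2+C\mathsf n^2.
\]
\end{lem}

\begin{proof}
Apply $K$ to the second equation and add the first. By \eqref{eq:K}, the term $V\,\d t$ cancels, and
\[
\d Z=\big(\nu\Delta_\beta Z+A^*+\sqrt\nu\,D^*\big)\d t+K\pd V\,\d W,
\]
where
\[
A^*=A+K(V+\pd P+g+\sqrt\nu\,B),\qquad D^*=D+\sqrt\nu\,(K\Delta_\beta V-\Delta_\beta KV).
\]
Since $L^1\subset H^{-1}$ and $\Delta_\beta$ is bounded from $L^2$ to $H^{-2}$, we have $\norm{A^*}_{H^1}+\norm{D^*}\lesssim\mathsf n$.

If $\nu=0$, then $\pd Z$ is an $L^2$-valued It\^o process. If $\nu>0$, then $\pd Z$ and $\phi\,\pd Z$ are It\^o processes in the triple $H^1\subset L^2\subset H^{-1}$. In either case It\^o's formula, polarised, gives the stated identity with
\[
I[\phi]=-2\int\pd(\phi\,\pd Z)\big(\nu\Delta_\beta Z+\sqrt\nu\,D^*\big)\d y+\int\phi\,\big(2\pd Z\,\pd A^*+(K\pd^2V)^2\big)\d y.
\]
The first bound follows from $\norm{Z-U}_{H^2}\lesssim\norm{V}$. For $\phi=1$ we obtain
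\[
I[1]\le-2\nu\beta_*^2\norm{\pd^2Z}^2+C\sqrt\nu\norm{\pd^2Z}\mathsf n+C\mathsf n^2.
\]
The second bound follows by Young's inequality, since $\norm{U}_{H^2}\lesssim\norm{\pd^2Z}+\mathsf n$.
\end{proof}

\subsection{Comparison of two solutions}

\begin{prop}\label{prop:key}
Let $X_1,X_2$ be solutions on the same stochastic basis, with $\norm{X_i(0)}_\cH^2\le N$. Suppose that their viscosities satisfy either $1\ge\nu_1\ge\nu_2>0$ or $\nu_1=\nu_2=0$. Let $h\in\R$, and let $\tau\le\tau_N(X_1)\wedge\tau_N(X_2)$ be a stopping time. Suppose that constants $L,\eta\ge0$ satisfy
\begin{equation}\label{eq:eta}
\norm{\Th\beta-\beta}_{W^{1,\infty}}\le\eta,\qquad
\abs{c'(\Th u_1)-c'(u_2)}\le L\abs{\Th u_1-u_2}+\eta
\end{equation}
on $[0,\tau]\times\T_\ell$. Then
\begin{align*}
&\Ex\Big[\sup_{t\le\tau}\norm{\Th X_1-X_2}_\cH^2+\nu_1\int_0^\tau\norm{\Th\bu_1-\bu_2}_{\cH^1}^2\,\d t\Big]\\
&\qquad\le C\,\Ex\Big[\norm{\Th X_1(0)-X_2(0)}_\cH^2+\eta^2+(\nu_1-\nu_2)\int_0^\tau\norm{X_2}_{\cH^1}^2\,\d t\Big],
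\end{align*}
where $C$ depends only on $N,L,T,\kappa,\sigma$.
\end{prop}

\begin{proof}
Rename $\Th X_1$ as $X_1$, and put $\beta_1=\Th\beta$, $\beta_2=\beta$, $\Delta_i=\Delta_{\beta_i}$ and $\nu=\nu_1$. We may assume that $\eta\le2\kappa+2\norm{\beta}_{W^{1,\infty}}$, because \eqref{eq:eta} always holds for that value. We work on $[0,\tau]$, and implicit constants depend only on $N,L,T,\kappa,\sigma$. Set $U=u_1-u_2$, $V=v_1-v_2$, and
\begin{align*}
\fd&=\norm{U}_{H^1}+\norm{V}+\eta,&
\lambda&=1+\nu_1\norm{X_1}_{\cH^1}^2+\nu_2\norm{X_2}_{\cH^1}^2,\\
\fe&=\sqrt{\nu_1-\nu_2}\,\norm{X_2}_{\cH^1},&
\Gamma&=\sqrt\lambda\,\fd+\fe.
\end{align*}
Then $\fd\lesssim1$ and $\int_0^\tau\lambda\,\d t\le T+2N$.

We first bound the forcing in the equation for $(U,V)$. We then correct $V$, construct a weight, and estimate the corrected velocity in the weighted norm. A Gronwall argument finishes the proof.

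\smallskip
\emph{Step 1: The equation for the difference.}
The pair $(U,V)$ solves \eqref{eq:lin} with $\beta=\beta_1$, $A=\mathsf A_1-\mathsf A_2$, $P=\mathsf P_1-\mathsf P_2$, $g=\mathsf g_1-\mathsf g_2$, and
\begin{align*}
\sqrt\nu\,D&=(\nu_1\Delta_1-\nu_2\Delta_2)u_2+\nu_1(\mathsf D_1-\mathsf D_2)+(\nu_1-\nu_2)\mathsf D_2,\\
\sqrt\nu\,B&=(\nu_1\Delta_1-\nu_2\Delta_2)v_2.
\end{align*}
If $\nu=0$ we take $D=B=0$. Put
\[
p=1+\abs{\pd u_1}+\abs{\pd u_2},\qquad\gamma=\abs{\pd U}+\big(\norm{U}_{L^\infty}+\eta\big)p.
\]
Then $\norm{p}\lesssim1$ and $\norm{\gamma}\lesssim\fd$. By \eqref{eq:eta},
\begin{equation}\label{eq:g}
\abs{g}+\abs{\mathsf D_1-\mathsf D_2}\lesssim p\gamma,\qquad
\norm{A}_{H^1}+\norm{P}+\norm{g}_{L^1}\lesssim\fd.
\end{equation}

For the viscous terms we use $\norm{p}_{L^\infty}\lesssim1+\norm{X_1}_{\cH^1}+\norm{X_2}_{\cH^1}$, $\norm{\mathsf D_i}\lesssim\norm{X_i}_{\cH^1}$, and
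\[
\norm{(\nu_1\Delta_1-\nu_2\Delta_2)f}_{H^{j-2}}\lesssim(\nu_1-\nu_2+\nu_2\eta)\norm{f}_{H^j},\qquad j=1,2.
\]
Since $\sqrt{\nu_1}\le\sqrt{\nu_2}+\sqrt{\nu_1-\nu_2}$ and $\fd\lesssim1$, these bounds give
\[
\norm{D}+\norm{B}_{H^{-1}}\lesssim\sqrt{\nu_1}\big(1+\norm{X_1}_{\cH^1}+\norm{X_2}_{\cH^1}\big)\fd+\fe\lesssim\Gamma.
\]
Thus Lemma \ref{lem:Z} applies with $\mathsf n\lesssim\Gamma$. For $Z=U+KV$ it gives
\begin{equation}\label{eq:Zest}
\d\norm{\pd Z}^2\le\big(-\alpha\nu\norm{U}_{H^2}^2+C\Gamma^2\big)\d t+\mu_1\,\d W,\qquad\abs{\mu_1}\lesssim\fd^2.
\end{equation}
The first equations of \eqref{eq:lin} and \eqref{eq:uv} also give
\begin{equation}\label{eq:Ut}
\norm{\pd_tU}\lesssim\nu\norm{U}_{H^2}+\Gamma,\qquad\norm{\pd_tu_1}\lesssim\sqrt\lambda.
\end{equation}

\smallskip
\emph{Step 2: A corrector for the velocity.}
Set $\Psi=K\pd P$ and $Y=V+\Psi$. We write
\begin{align*}
P&=\beta_2^2\,\pd\big(G(u_1)-G(u_2)\big)+(\beta_1^2-\beta_2^2)\,\pd G(u_1),\\
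\pd_t\big(G(u_1)-G(u_2)\big)&=c(u_2)^2\pd_tU+\big(c(u_1)^2-c(u_2)^2\big)\pd_tu_1.
\end{align*}
The operator $K\pd$ maps $H^{-1}$ to $L^2$ and $L^2$ to $H^1$. Hence $\Psi$ is absolutely continuous in time with values in $L^2$, and by \eqref{eq:Ut},
\begin{equation}\label{eq:Psi}
\norm{\Psi}\lesssim\norm{U}+\eta,\qquad\norm{\Psi}_{H^1}\lesssim\fd,\qquad\norm{\pd_t\Psi}\lesssim\nu\norm{U}_{H^2}+\Gamma.
\end{equation}
In particular, $\norm{Y}\lesssim\fd$. By \eqref{eq:K}, $\pd P=\Psi-\frac12\pd^2\Psi$, and so
\[
\d Y=\big(\tfrac12\pd^2Y-\pd^2\Psi+Q\big)\d t+(\pd Y-\pd\Psi)\,\d W,
\]
where
\[
Q=g+\Psi+\pd_t\Psi+Q^{\mathrm v},\qquad Q^{\mathrm v}=\nu\Delta_1V+\sqrt\nu\,B.
\]
Apart from $Q$, this equation has constant coefficients, so mollification produces no commutator. Write $f_\ep=J_\ep f$. It\^o's formula gives
\begin{equation}\label{eq:Y2}
\begin{aligned}
\d(Y_\ep^2)&=\Big[\tfrac12\pd^2(Y_\ep^2)-2\pd(Y_\ep\pd\Psi_\ep)+(\pd\Psi_\ep)^2+2Y_\ep Q_\ep\Big]\d t\\
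&\quad+\Big[\pd(Y_\ep^2)-2Y_\ep\pd\Psi_\ep\Big]\d W.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: The weight.}
Let $z_i=u_i+Kv_i$, and define
\[
\rho=1+(\pd z_1)^2+(\pd z_2)^2,\qquad\Phi=K\rho.
\]
We have $\norm{\rho}_{L^1}\lesssim1$. Since $\norm{K\pd v_i}_{L^\infty}\lesssim1$, we also have $p^2\lesssim\rho$. By \eqref{eq:g} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:geps}
\abs{g_\ep}^2\lesssim\rho_\ep\,J_\ep(\gamma^2)\quad\text{pointwise}.
\end{equation}
The properties of $K$ give
\begin{equation}\label{eq:Phi}
\Phi_\ep\ge1,\qquad\norm{\Phi_\ep}_{W^{1,\infty}}\lesssim1,\qquad\tfrac12\pd^2\Phi_\ep=\Phi_\ep-\rho_\ep.
\end{equation}

Each $(u_i,v_i)$ solves \eqref{eq:lin} with viscosity $\nu_i$, $D=\sqrt{\nu_i}\,\mathsf D_i$, $B=0$ and $\mathsf n^2\lesssim\lambda$. Apply Lemma \ref{lem:Z} to it with $\phi=\mathsf k_\ep(y-\cdot)$. These functions are smooth, and bounded in $W^{1,\infty}$ uniformly in $y$ and $\ep$. We find
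\[
\d\Phi_\ep=\Phi^\flat_\ep\,\d t+\Phi^\sharp_\ep\,\d W,\qquad
\Phi^\sharp_\ep=2J_\ep K\sum_{i=1}^2\big(\pd z_i\,K\pd^2v_i\big),
\]
where, uniformly in $\ep$,
\begin{equation}\label{eq:dPhi}
\big\|\Phi^\flat_\ep\big\|_{L^\infty}\lesssim\lambda,\qquad\big\|\Phi^\sharp_\ep\big\|_{W^{1,\infty}}\lesssim1.
\end{equation}
The last bound holds because the sum defining $\Phi^\sharp_\ep$ is bounded in $L^1$.

\smallskip
\emph{Step 4: The weighted estimate.}
Both $\Phi_\ep$ and $Y_\ep$ are It\^o processes with values in smooth functions. The product rule, \eqref{eq:Y2}, \eqref{eq:Phi} and integration by parts give
\[
\d\int\Phi_\ep Y_\ep^2\,\d y=\Big[-\int\rho_\ep Y_\ep^2\,\d y+2\int\Phi_\ep Y_\ep Q_\ep\,\d y+I_\ep\Big]\d t+\mu_{2,\ep}\,\d W,
\]
where
\begin{align*}
I_\ep&=\int\big(\Phi_\ep+\Phi^\flat_\ep-\pd\Phi^\sharp_\ep\big)Y_\ep^2+2\big(\pd\Phi_\ep-\Phi^\sharp_\ep\big)Y_\ep\pd\Psi_\ep+\Phi_\ep(\pd\Psi_\ep)^2\,\d y,\\
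\mu_{2,\ep}&=\int\big(\Phi^\sharp_\ep-\pd\Phi_\ep\big)Y_\ep^2-2\Phi_\ep Y_\ep\pd\Psi_\ep\,\d y.
\end{align*}
By \eqref{eq:Psi}, \eqref{eq:Phi} and \eqref{eq:dPhi}, we have $\abs{I_\ep}\lesssim\lambda\fd^2$ and $\abs{\mu_{2,\ep}}\lesssim\fd^2$.

The negative term absorbs the quadratic source. Indeed, by \eqref{eq:geps},
\[
2\int\Phi_\ep Y_\ep g_\ep\,\d y\le\int\rho_\ep Y_\ep^2\,\d y+C\norm{\gamma}^2\le\int\rho_\ep Y_\ep^2\,\d y+C\fd^2.
\]
By \eqref{eq:Psi}, the terms $\Psi+\pd_t\Psi$ in $Q$ contribute at most $C\Gamma^2+C\nu\fd\norm{U}_{H^2}$.

Now let $\ep\downarrow0$. For each $t$, we have $\Phi_\ep\to\Phi$ in $C^1$, $Y_\ep\to Y$ in $L^2$ and $\Psi_\ep\to\Psi$ in $H^1$, and $\Phi_\ep^\sharp$ converges uniformly in $y$. Thus $\mu_{2,\ep}$ converges boundedly to some $\mu_2$ with $\abs{\mu_2}\lesssim\fd^2$. The stochastic integrals therefore converge in $L^2(\Omega;C([0,T]))$.

If $\nu>0$, then $\Phi_\ep Y_\ep\to\Phi Y$ in $L^2_tH^1$ and $Q^{\mathrm v}_\ep\to Q^{\mathrm v}$ in $L^2_tH^{-1}$. Since $\pd Y=\pd V+\pd\Psi$ and $\Phi\ge1$, the limit of the viscous terms satisfies
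\begin{align*}
2\langle Q^{\mathrm v},\Phi Y\rangle
&=-2\nu\int\beta_1\pd V\,\pd(\beta_1\Phi Y)\,\d y+2\sqrt\nu\,\langle B,\Phi Y\rangle\\
&\le-2\nu\beta_*^2\norm{\pd V}^2+C\sqrt\nu\norm{\pd V}\Gamma+C\Gamma^2\le-\nu\beta_*^2\norm{\pd V}^2+C\Gamma^2.
\end{align*}
Almost surely, for all $t\le\tau$, we obtain
\begin{equation}\label{eq:Yest}
\begin{aligned}
\Big[\int\Phi Y^2\,\d y\Big]_0^t&+\nu\beta_*^2\int_0^t\norm{\pd V}^2\,\d t'\\
&\le C\int_0^t\Gamma^2+\nu\fd\norm{U}_{H^2}\,\d t'+\int_0^t\mu_2\,\d W.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 5: Conclusion.}
Define
\[
\cL=\eta^2+\norm{U}^2+\norm{\pd Z}^2+\int\Phi Y^2\,\d y.
\]
By \eqref{eq:Psi}, $\norm{V}\le\norm{Y}+C(\norm{U}+\eta)$. Also $\norm{\pd U}\le\norm{\pd Z}+C\norm{V}$. Hence $\cL\simeq\fd^2$.

By \eqref{eq:Ut}, $\frac{\d}{\d t}\norm{U}^2\lesssim\Gamma^2+\nu\fd\norm{U}_{H^2}$. Add this to \eqref{eq:Zest} and \eqref{eq:Yest}, and absorb the terms $\nu\fd\norm{U}_{H^2}$ by Young's inequality. For some $\alpha'>0$ and all $t\le\tau$,
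\[
\cL(t)+\alpha'\nu\int_0^t\norm{(U,V)}_{\cH^1}^2\,\d t'\le\Xi(t):=\cL(0)+C_1\int_0^{t\wedge\tau}\lambda\cL+\fe^2\,\d t'+\int_0^{t\wedge\tau}\mu\,\d W,
\]
where $\abs{\mu}\lesssim\cL\lesssim1$.

Let $\tilde\Xi(t)=\Xi(t)\exp\big(-C_1\int_0^{t\wedge\tau}\lambda\,\d t'\big)$. This process is continuous and non-negative, and $\tilde\Xi\simeq\Xi$. Since $\cL\le\Xi$ on $[0,\tau]$,
\[
\d\tilde\Xi\le C_1\mathbf 1_{\{t\le\tau\}}\fe^2\,\d t+\tilde\mu\,\d W,
\]
where $\tilde\mu$ is bounded and $\abs{\tilde\mu}\lesssim\tilde\Xi$. Put $m=\Ex\big[\cL(0)+C_1\int_0^\tau\fe^2\,\d t\big]$, which is finite. Then $\Ex\,\tilde\Xi(t)\le m$ for each $t$, and $\Ex\sup_t\tilde\Xi<\infty$. The Burkholder--Davis--Gundy inequality gives
\[
\Ex\sup_{t\le T}\tilde\Xi\le m+C\,\Ex\Big(\sup_{t\le T}\tilde\Xi\int_0^T\tilde\Xi\,\d t\Big)^{1/2}\le m+\frac12\Ex\sup_{t\le T}\tilde\Xi+CTm.
\]
Hence $\Ex\sup_t\Xi\lesssim m$. By \eqref{eq:equiv}, this is the claim.
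\end{proof}

\begin{rem}\label{rem:L}
On $[0,\tau]$ we have $\abs{u_i}\le C\sqrt N$. If $c'$ is locally Lipschitz, then \eqref{eq:eta} holds with $\eta=C\abs{h}$, and with $L$ the Lipschitz constant of $c'$ on this range.
\end{rem}

\section{Existence and uniqueness of inviscid solutions}\label{sec:limit}

\subsection{Regularity and compactness}
We first compare a solution with its own translates.

\begin{lem}\label{lem:Hs}
Suppose that $c'$ is locally Lipschitz. Let $X$ be a solution with $\nu\in[0,1]$ and $\norm{\Xin}_\cH^2\le N$. For $s\in[0,1]$,
\[
\Ex\sup_{t\le\tau_N(X)}\norm{X}_{\cH^s}^2\le C_{N,s}\big(1+\Ex\norm{\Xin}_{\cH^s}^2\big),
\]
uniformly in $\nu$.
\end{lem}

\begin{proof}
The case $s=0$ is trivial. Proposition \ref{prop:key} with $X_1=X_2=X$, together with Remark \ref{rem:L}, gives
\[
\Ex\sup_{t\le\tau_N}\norm{\Th X-X}_\cH^2\le C_N\big(\Ex\norm{\Th\Xin-\Xin}_\cH^2+h^2\big).
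\]
For $0<s<1$, integrate against $h^{-1-2s}\,\d h$ over $(0,1)$, and use the characterisation of $H^s$ by differences. For $s=1$, divide by $h^2$, let $h\downarrow0$, and use Fatou's lemma.
\end{proof}

The next lemma requires only $c\in C^1$.

\begin{lem}\label{lem:tight}
Let $X^\nu$, $\nu\in(0,1]$, be solutions with a common datum. Their laws are tight on $C([0,T];\cH)$, and
\begin{equation}\label{eq:nodiss}
\nu\int_0^T\norm{X^\nu}_{\cH^1}^2\,\d t\to0\quad\text{in probability as }\nu\downarrow0.
\end{equation}
The same holds if, in the equation for $X^\nu$, the speed $c$ is replaced by its mollification $c_\nu$ at scale $\nu$.
\end{lem}

\begin{proof}
We may take the datum bounded. Fix a large $N$, and write $\tau_N=\tau_N(X^\nu)$. On $[0,\tau_N]$ we have $\abs{u}\le C\sqrt N$ and $\abs{\Th u-u}\le C\sqrt{N\abs{h}}$. Let $\omega$ be a modulus of continuity of $c'$ on $[-C\sqrt N-1,C\sqrt N+1]$. It also serves for each $c_\nu'$ on the range of $u$. Then \eqref{eq:eta} holds for $X_1=X_2=X^\nu$, with $L=0$ and $\eta=C\abs{h}+\omega\big(C\sqrt{N\abs{h}}\big)$.

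Apply Proposition \ref{prop:key} and average over $h$ against the mollifier. This gives
\begin{equation}\label{eq:equi}
\Ex\Big[\sup_{t\le\tau_N}\norm{J_\ep X^\nu-X^\nu}_\cH^2+\nu\int_0^{\tau_N}\norm{J_\ep\bu^\nu-\bu^\nu}_{\cH^1}^2\,\d t\Big]\le\varpi_N(\ep),
\end{equation}
where $\varpi_N$ does not depend on $\nu$, and $\varpi_N(\ep)\to0$ as $\ep\downarrow0$.

Since $\norm{J_\ep\bu^\nu}_{\cH^1}\le C_N/\ep$, it follows from \eqref{eq:equiv} that
\[
\Ex\,\nu\int_0^{\tau_N}\norm{X^\nu}_{\cH^1}^2\,\d t\le C_N\big(\varpi_N(\ep)+\nu\ep^{-2}\big).
\]
Let $\nu\downarrow0$, then $\ep\downarrow0$, and then $N\uparrow\infty$ using \eqref{eq:tau}. This proves \eqref{eq:nodiss}.

On $[0,\tau_N]$, the drift and diffusion coefficients of \eqref{eq:main} are bounded in $\cH^{-2}$. So the process $\hat X=J_\ep X^\nu(\cdot\wedge\tau_N)$ satisfies
\[
\Ex\big\|\hat X(t)-\hat X(t')\big\|_\cH^4\le C_{N,\ep}\abs{t-t'}^2.
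\]
It takes values in a fixed ball of $\cH^1$, which is compact in $\cH$. By Kolmogorov's criterion and the Arzel\`a--Ascoli theorem, these processes have tight laws for fixed $N$ and $\ep$. By \eqref{eq:tau} and \eqref{eq:equi}, they approximate $X^\nu$ in probability in $C([0,T];\cH)$, uniformly in $\nu$. This proves tightness.
\end{proof}

\subsection{Pathwise solutions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\nu>0$, part (i) follows from Lemmas \ref{lem:energy} and \ref{lem:visc}. We use Proposition \ref{prop:key} below with $h=\eta=0$, as Remark \ref{rem:L} allows.

\smallskip
\emph{Step 1: Uniqueness.}
Two solutions with $\nu=0$ and the same bounded datum agree up to $\tau_N(X_1)\wedge\tau_N(X_2)$, by Proposition \ref{prop:key}. Almost surely, this time equals $T$ for large $N$.

\smallskip
\emph{Step 2: The viscous solutions are Cauchy.}
Assume that $\norm{\Xin}_{\cH^s}\le M$ for some $s\in[0,1]$. Let $0<\nu'\le\nu\le1$ and $0<\ep\le1$. Let $\hat X$ be the solution with viscosity $\nu'$ and datum $J_\ep\Xin$. For $N\ge M^2$, let $\tau$ be the minimum of the times $\tau_N$ of $X^\nu$, $X^{\nu'}$ and $\hat X$. Lemma \ref{lem:Hs}, used with exponent $1$, gives
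\[
\Ex\sup_{t\le\tau}\big\|\hat X\big\|_{\cH^1}^2\le C_N\,\ep^{2s-2}.
\]
Apply Proposition \ref{prop:key} to the pairs $(X^\nu,\hat X)$ and $(X^{\nu'},\hat X)$. With \eqref{eq:tau} and Chebyshev's inequality, we get for $r>0$
\begin{equation}\label{eq:cauchy}
\Pb\Big(\sup_{t\le T}\big\|X^\nu-X^{\nu'}\big\|_\cH>r\Big)\le\frac{CM^2}{N}+\frac{C_N}{r^2}\Big(\Ex\norm{J_\ep\Xin-\Xin}_\cH^2+\nu\ep^{2s-2}\Big).
\end{equation}
Take $s=0$ and $\ep=\nu^{1/4}$. Then \eqref{eq:cauchy} shows that $X^\nu$ is Cauchy in probability in $C([0,T];\cH)$ as $\nu\downarrow0$. Call the limit $X^0$.

\smallskip
\emph{Step 3: The limit.}
The drift and diffusion coefficients in \eqref{eq:main} are jointly continuous in $(\nu,X)\in[0,1]\times\cH$, with values in $\cH^{-2}$. Hence $X^0$ solves \eqref{eq:main} with $\nu=0$. By \eqref{eq:nodiss}, the equality \eqref{eq:energy} also passes to the limit. This proves (i). In particular, \eqref{eq:moments} and \eqref{eq:tau} hold for all $\nu\in[0,1]$.

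\smallskip
\emph{Step 4: The remaining claims.}
Part (ii) follows from Lemma \ref{lem:Hs}, \eqref{eq:tau}, and the embedding $H^s\subset L^\infty$ for $s>1/2$.

For the rate in (iii), let $\nu'\downarrow0$ in \eqref{eq:cauchy}, and take $\ep=\sqrt\nu$. Since $\norm{J_\ep\Xin-\Xin}_\cH\le CM\ep^s$, the last bracket in \eqref{eq:cauchy} is $O(\nu^s)$, which gives the rate.

Suppose that $\Ex\norm{\Xin}_\cH^p<\infty$. Use \eqref{eq:moments} with exponent $2p$ on $\{\norm{\Xin}_\cH\le M\}$, and with exponent $p$ on the complement. This shows that the variables $\sup_t\norm{X^\nu}_\cH^p$ are uniformly integrable, so the convergence holds in $L^p(\Omega)$.

For (iv), choose $N$ by \eqref{eq:tau} so that $\Pb(\tau_N(X_1)\wedge\tau_N(X_2)<T)\le\ep/2$. Then apply Proposition \ref{prop:key} and Chebyshev's inequality.
\end{proof}

\subsection{Martingale solutions}

\begin{proof}[Proof of Theorem \ref{thm:mart}]
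Let $X^\nu$ be either the given viscous solutions, or those supplied by Lemma \ref{lem:visc} for the mollified speeds $c_\nu$. The second family always exists, and its coefficients $a_\nu$ converge to $a$ in $C^1_{\mathrm{loc}}(\R)$. By Lemma \ref{lem:tight}, every sequence $\nu\downarrow0$ has a subsequence along which $(X^\nu,W)$ converges in law in $C([0,T];\cH\times\R)$. Call the limit $(\tilde X,\tilde W)$.

Independence of the increments of $W$ from the past is preserved under convergence in law. So $\tilde W$ is a Brownian motion for the usual augmentation of the filtration generated by $(\tilde X,\tilde W)$.

Test \eqref{eq:main} against a smooth function. In the resulting identity, and in \eqref{eq:energy}, each stochastic integrand is a continuous real function of $X^\nu(t)\in\cH$. By tightness, the left-point Riemann sums converge in probability to the stochastic integral, uniformly in $\nu$. These sums are continuous functions of $(X^\nu,W)$. The dissipation term vanishes in the limit by \eqref{eq:nodiss}. All other terms are continuous functions of the path, and converge uniformly on compact sets of paths to the corresponding inviscid terms. Thus both identities hold for $(\tilde X,\tilde W)$ with $\nu=0$.
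\end{proof}

\section{Degenerate noise}\label{sec:sharp}

We return to the variable $x$, and $\norm{\cdot}$ now denotes the norm of $L^2(\T)$. Near a zero of $\sigma$, a sufficiently narrow wave travels many times its own width before it feels the noise.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We may assume that $\sigma(0)=0$. Choose $r_0$ with $a'(r_0)\ne0$. Fix $\chi\in C^\infty(\T)$ with $\chi=1$ on $[-\frac14,\frac14]$ and $\int_\T\chi\,\d x=0$. Fix $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$ and $\int(\psi')^2=1$.

\smallskip
\emph{Step 1: Approximate solutions.}
Let $n\ge1$, $r\in[r_0,r_0+1]$, $k>4(1+\kappa n)$ and $0<\nu\le k^{-2}$, with $n/k\le T$. For $0\le t\le n/k$ and $\abs{x}\le\frac12$, define $\bar X=(\bar w,\bar v)$ by
\[
\bar w=r\chi(x)+k^{-1/2}\psi\big(k(x+a(r)t)\big),\qquad\bar v=k^{1/2}\psi'\big(k(x+a(r)t)\big).
\]
Then $\norm{\bar X}_\cH\le C$, uniformly in all parameters, and
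\[
\pd_t\bar w=a(r)\bar v,\qquad\pd_x\bar w=r\chi'+\bar v,\qquad\pd_t\bar v=a(r)\pd_x\bar v.
\]
Let $X$ be the solution with datum $\bar X(0)$ and viscosity $\nu$, and put $\tilde X=(\tilde w,\tilde v)=X-\bar X$. We claim that
\begin{equation}\label{eq:approx}
\Ex\big\|\tilde X(n/k)\big\|_\cH^2\le C_n/k,
\end{equation}
where $C_n$ does not depend on $k$, $r$ or $\nu$.

Writing $a=a(w)$, we have
\begin{align*}
\pd_t\tilde w&=\nu\pd_{xx}^2\tilde w+a\tilde v+f_1-\theta\int_\T av\,\d x,\\
\d\tilde v&=\Big[\nu\pd_{xx}^2\tilde v+a\,\pd_{xx}^2\tilde w+\tfrac12b\,\pd_x(b\,\pd_x\tilde v)+f_2\Big]\d t+b\,\pd_x(\tilde v+\bar v)\,\d W,
\end{align*}
where
\begin{align*}
f_1&=\nu\pd_{xx}^2\bar w+(a-a(r))\bar v,\\
f_2&=\nu\pd_{xx}^2\bar v+ar\chi''+(a-a(r))\pd_x\bar v+\tfrac12b\,\pd_x(b\,\pd_x\bar v).
\end{align*}
The cancellations in the proof of Lemma \ref{lem:energy} give
\begin{align*}
\d\cE(\tilde X)&\le\Big[2\langle\pd_x\tilde w,\pd_xf_1\rangle+2\big\langle\tilde v,f_2-\pd_x(b^2\pd_x\bar v)\big\rangle+\norm{b\,\pd_x\bar v}^2+C\norm{\tilde v}^2\Big]\d t\\
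&\quad+\d\mathcal M,
\end{align*}
where $\mathcal M$ is a martingale by \eqref{eq:moments}.

We have $\|\pd_x^j\bar v\|\le Ck^j$ for $j\le2$, and $\norm{\bar v}_{L^\infty}\le Ck^{1/2}$. The support of $\bar v$ lies in $\abs{x}\le(1+\kappa n)/k$. On this set $\chi=1$, and
\[
\abs{b}\le C_n/k,\qquad\abs{a-a(r)}\le C\abs{w-r}\le C\big(\|\tilde X\|_\cH+k^{-1/2}\big).
\]
Also $\norm{\pd_xa}\le C(1+\|\tilde X\|_\cH)$ and $\nu k^2\le1$. Therefore
\begin{gather*}
\norm{b\,\pd_x\bar v}+\norm{b\,\pd_x(b\,\pd_x\bar v)}+\norm{\pd_x(b^2\pd_x\bar v)}\le C_n,\\
\norm{\pd_xf_1}+\norm{f_2}\le C_n\big(k\|\tilde X\|_\cH+k^{1/2}\big).
\end{gather*}
Finally, $\big|\frac{\d}{\d t}\int_\T\tilde w\,\d x\big|\le C(1+\|\tilde X\|_\cH)$. Combining these bounds, we get
\[
\Ex\big\|\tilde X(t)\big\|_\cH^2\le C_n\int_0^t\Big(k\,\Ex\big\|\tilde X\big\|_\cH^2+1\Big)\d t'.
\]
Gronwall's inequality on $[0,n/k]$ proves \eqref{eq:approx}.

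\smallskip
\emph{Step 2: Separation.}
Take $r_1=r_0$ and $r_2=r_0+n^{-1/2}$. The corresponding data have zero-mean first components, and their distance in $\cH$ is $n^{-1/2}\norm{\chi'}$. For large $n$,
\[
n\abs{a(r_1)-a(r_2)}\ge\tfrac12\abs{a'(r_0)}\sqrt n>2.
\]
So at time $n/k$ the functions $\bar v_1$ and $\bar v_2$ have disjoint supports, and $\norm{\bar v_1-\bar v_2}=\sqrt2$. Choose $k=k_n$ so large that $n/k_n\to0$ and $C_n/k_n\to0$. With $t_n=n/k_n$ and $\nu_n=k_n^{-2}$, the theorem follows from \eqref{eq:approx}.
\end{proof}

\begin{rem}
Suppose that $\theta=0$, that $c$ is smooth and non-constant, and that $\sigma$ vanishes on an interval. Then wave-breaking does occur. The blow-up solutions of \cite{GHZ} are constant outside a bounded set up to their breaking time. Equation \eqref{eq:det} is invariant under translations and under simultaneous dilation of $t$ and $x$, so this set can be placed inside the interval. The noise then vanishes on these solutions, and they solve \eqref{eq:main} with $\nu=0$. We do not know whether breaking can occur when the zeros of $\sigma$ are isolated.
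\end{rem}

\end{document}
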